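# Vanishing cycles and monodromy on surfaces that need not be smooth or simply connected

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the vanishing cycles and the monodromy group of a sufficiently ample linear system on any normal projective surface whose smooth locus has virtually polycyclic fundamental group. This includes all projective toric surfaces, all smooth surfaces with finite fundamental group, and all smooth surfaces of Kodaira dimension zero. The higher spin structure of the simply connected theory is replaced by a central extension of the fundamental group. The monodromy can be smaller than the stabilizer of this structure, and the quotient is computed by three-dimensional bordism.

## 1. Introduction

Let $X$ be a normal complex projective surface with smooth locus $X^\circ$ and $\nu$ singular points. Let $L$ be a very ample line bundle. Let $\mathcal U\subset H^0(X,L)$ be the set of sections whose zero scheme is a smooth curve in $X^\circ$. Fix one such curve $\Sigma$, of genus $g$.

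The *monodromy group* $\Gamma$ is the image of $\pi_1(\mathcal U)$ in the mapping class group $\mathrm{Mod}(\Sigma)$. A simple closed curve on $\Sigma$ is a *vanishing cycle* if it is contracted along a path in $\mathcal U$ that tends to a one-nodal curve in $X^\circ$. Donaldson [D] asked which curves are vanishing cycles.

### Previous results

Suppose that $X$ is smooth, and let $r$ be the largest order of a root of $K_X\otimes L$.

* For toric $X$, Crétois and Lang [CL1, CL2] determined $\Gamma$ and the vanishing cycles when $r\le2$ and in the hyperelliptic case.
* Salter [S] determined the vanishing cycles on toric $X$ for all $r$. Together with Calderon–Salter [CS1], this identifies $\Gamma$ with the stabilizer of an $r$-spin structure, in the non-hyperelliptic case with $g\ge5$.
* Banerjee and Salter proved the same description for complete intersections [BS1]. They then proved it for every smooth **simply connected** $X$, when $L$ is the product of a 6-jet ample and a very ample bundle [BS2].

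The last theorem is the most general one I know. It is false without simple connectivity: Banerjee [B] showed that $\pi_1(X)$ can force $\Gamma$ to have infinite index. Here we allow both singularities and a nontrivial fundamental group.

### Statement of results

Let $Y\to X^\circ$ be the complement of the zero section in $(K_{X^\circ}\otimes L)^{-1}$. Put
$$\widehat G=\pi_1(Y),\qquad G=\pi_1(X^\circ)=\widehat G/\langle z\rangle ,$$
where the central element $z$ is the class of a fibre. Adjunction identifies $T\Sigma$ with $(K\otimes L)^{-1}|_\Sigma$. So the unit tangent bundle $U\Sigma$ maps to $Y$, and we obtain
$$\rho:\pi_1(U\Sigma)\to\widehat G .$$
The map $U\Sigma\to Y$ varies continuously over $\mathcal U$. Hence $\Gamma$ lies in the group $M$ of mapping classes that preserve $\rho$ up to conjugacy. For a curve $c$, let $\hat c$ be the loop of its unit tangent vectors.

We assume the following.

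* **(H1)** $L$ is a tensor product of at least $10+2\nu$ very ample line bundles.
* **(H2)** $G$ is virtually polycyclic, and $g\ge 6n(G)+43$.

The integer $n(G)$ is defined before Lemma 2.3. It satisfies $n(\mathbb Z^k)\le k$, and $n(G)\le 2|G|-2$ for finite $G$. If $G$ is virtually polycyclic, both hypotheses hold for all high powers of any ample bundle.

**Theorem A.** *Assume (H1) and (H2). A simple closed curve $c\subset\Sigma$ is a vanishing cycle if and only if*

1. *$\rho(\hat c)=1$, and*
2. *$\Sigma\setminus c$ is connected and $\pi_1(\Sigma\setminus c)\to G$ is onto.*

To describe $\Gamma$, put $\mathbb G=(\widehat G\times\mathbb R)/\langle(z^{-1},2\pi)\rangle$. The projection $\mathbb G\to SO(2)$ has kernel $\widehat G$ and induces $\theta:B\mathbb G\to BSO(2)$. A *$\theta$-structure* on an oriented plane bundle is a lift of its structure group to $\mathbb G$. Up to isomorphism, it is a conjugacy class of homomorphisms from $\pi_1$ of the circle bundle to $\widehat G$ that send the fibre to $z$.

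Let $\Omega=\pi_1MT\theta$. This is the bordism group of closed 3-manifolds equipped with a plane bundle $E$, a $\theta$-structure on $E$, and a stable isomorphism of the tangent bundle with $E\oplus\mathbb R$. Stably framed manifolds give a map $\pi_3^s\to\Omega$.

For $f\in M$, the structure $\rho$ extends to the vertical tangent bundle of the mapping torus of $f$. Each extension gives a class in $\Omega$, where the base circle has its bounding framing. Let $\mathcal A$ be the quotient of $\Omega$ by the image of $\pi_3^s$ and by all classes obtained from $f=\mathrm{id}$. Mapping tori define a homomorphism
$$\beta:M\to\mathcal A .$$

**Theorem B.** *Assume (H1) and (H2). Then $\beta$ is onto, and its kernel is the group generated by the Dehn twists about vanishing cycles. If $X$ is smooth, the sequence*
$$1\to\Gamma\to M\xrightarrow{\ \beta\ }\mathcal A\to0$$
*is exact. In general, $\Gamma$ is the preimage of the subgroup of $\mathcal A$ generated by the $\nu$ classes $\beta(h_x)$. Here $h_x$ is the monodromy around the hyperplane of sections vanishing at the singular point $x$.*

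**Corollary C.** *Assume (H1) and (H2).*

1. *$\Gamma$ has finite index in $\mathrm{Mod}(\Sigma)$ if and only if $G$ is finite. In particular, the index is finite for every projective toric surface and every Enriques surface.*
2. *If $X^\circ$ is simply connected, for instance if $X$ is a weighted projective plane, then $\Gamma$ is the full stabilizer of the higher spin structure $\rho$.*
3. *If $X$ is an abelian surface, then $M/\Gamma$ is an abelian group of rank $4$.*

Thus the equality "monodromy = stabilizer" of [CL2] and [BS2] extends to singular surfaces with simply connected smooth locus, but fails in general.

We do not improve the ampleness bounds of [S] and [BS2] in the cases they cover. Our geometric argument (Section 4) works for every $G$. The restriction on $G$ enters the proofs of Theorems A and B only through the finiteness of $n(G)$.

**Sources of the method.** Reducible curves and surface braids are used as in [BS1, BS2]. Disc-pushing subgroups come from [S]. The connectivity arguments follow an idea of Putman [P]. The main new steps are Propositions 4.1 and 6.2.

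## 2. Structures on surfaces

In this section $\widehat G$ is any group with a central element $z$, and $G=\widehat G/\langle z\rangle$. Surfaces are compact, connected and oriented. Curves on them are simple and closed. A *block* is a surface with exactly one boundary circle, and $\natural$ denotes boundary connected sum. A *tether* is an embedded arc joining a block to the boundary of the ambient surface.

A *structure* on a surface $S$ is a surjection $\rho:\pi_1(US)\to\widehat G$ sending the fibre to $z$. It induces $\bar\rho:\pi_1(S)\to G$. We use the following terms.

* A curve or subsurface is *null* if $\bar\rho$ is trivial on it.
* A curve $c$ is *flat* if $\rho(\hat c)=1$.
* A *handle* is a pair of flat curves crossing once.
* A *lever* is a pair $(a,b)$ of oriented curves crossing once, with $\rho(\hat a)=1$ and $\rho(\hat b)=z$.

Let $M(S)$ be the group of mapping classes preserving $\rho$. For a block we put the base point over the boundary and require exact equality. For a closed surface we allow conjugation.

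The twist $T_c$ changes a path in $US$ by inserting $\hat c^{\pm1}$ at each crossing of $c$. To see this, trivialize the tangent bundle near $c$ by the direction of $c$, which $T_c$ preserves. So twists about flat curves lie in $M(S)$. The twists about curves that belong to handles generate a normal subgroup $\mathcal T(S)\le M(S)$.

A *framing* $\phi$ is a structure with $\widehat G=\mathbb Z$ and $z=1$. We write $\phi(c)$ for the winding number $\phi(\hat c)$. Every null subsurface with boundary has a *compatible* framing, meaning that $\rho=z^\phi$ on it. On a null block, the winding numbers of a geometric symplectic basis can be lifted to $\mathbb Z$ arbitrarily.

We use these known facts.

* **(F1)** [HJ] Winding numbers satisfy $\phi(T_c(d))=\phi(d)+\langle d,c\rangle\phi(c)$. Their sum over the oriented boundary of a subsurface is its Euler characteristic.
* **(F2)** [RW, Theorem 2.9] Two framings of a block of genus at least $2$ differ by a mapping class if and only if they have the same Arf invariant $\sum(\phi(a_i)+1)(\phi(b_i)+1)\bmod 2$.
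* **(F3)** [CS2, Theorem B and §4] On a block of genus at least $5$, the stabilizer of a framing is generated by twists about nonseparating curves of winding number $0$.
* **(F4)** [P, Theorem D] In a surface of genus $h$, consider the complex whose simplices are sets of isotopy classes of disjoint embeddings of a genus $k$ block. It is $\frac{h-2k-1}{k+1}$-connected. The same holds for blocks tethered to a given interval in the boundary.

**Lemma 2.1.**

(a) *Let $c,c'$ be null curves crossing once, and suppose that some flat curve misses both. For every $k$ there is a curve $c''$ crossing $c$ once with $\rho(\hat c'')=z^k$.*

(b) *Every framed block has a geometric symplectic basis whose pairs have winding numbers of the form $(0,k_i)$.*

(c) *A framed surface of genus $h\ge2$ contains $h-1$ disjoint once-crossing pairs with any prescribed winding numbers $(0,k_i)$. In a framed block of genus at least $2$, every nonseparating curve of winding number $0$ is crossed once by another such curve.*

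*Proof.* (a) The complement of $c\cup c'$ is connected. So we can band-sum $c'$ with a parallel copy of the flat curve, starting from either side of $c'$. By (F1), this multiplies $\rho(\hat c')$ by $z$ or $z^{-1}$, according to the side. Repeat as needed.

(b) Apply (F1) and the Euclidean algorithm in each one-holed torus.

(c) By (b), each one-holed torus contains a curve of winding number $0$. In genus at least $2$, so does its complement. Apply (a), remove the resulting torus, and induct. The last assertion follows in the same way. ∎

**Lemma 2.2.** *Let $W$ be a framed block of genus $h\ge5$. Let $\iota,\iota'$ embed a block of genus at most $h-2$ in $W$ and pull back the same winding numbers. Then a product of twists about nonseparating curves of winding number $0$ carries $\iota$ to $\iota'$. The same holds for tethered embeddings.*

*Proof.* Add tethers if necessary, and choose $f\in\mathrm{Mod}(W)$ with $f\iota=\iota'$. The framings $\phi$ and $f^*\phi$ agree on the image of $\iota$. They therefore have equal Arf invariants on the complementary block, which has genus at least $2$. By (F2) we can correct $f$ on that block so that it preserves $\phi$. Now apply (F3). ∎

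Let $n(G)$ be the least $n$ such that every homomorphism from $\pi_1$ of a genus $n+1$ block to $G$ is trivial on some one-holed torus. By removing such tori one at a time and joining them by bands, we see that a block of genus $h>n(G)$ contains a null block of genus $h-n(G)$.

**Lemma 2.3.** *If $G$ is virtually polycyclic, then $n(G)$ is finite.*

*Proof.* For $K$ normal in $G$, the preceding remark gives $n(G)\le n(K)+n(G/K)$. So it suffices to treat $\mathbb Z$ and finite groups. We have $n(\mathbb Z)\le1$, because $\mathrm{Sp}_4(\mathbb Z)$ is transitive on primitive vectors.

For $|G|=k$ we use the pigeonhole argument of [DT]. Take $k$ disjoint tethered tori with standard loops $a_i,b_i$. Two of the partial products $a_1\cdots a_j$, for $0\le j\le k$, have the same image in $G$. Hence some $a_{i+1}\cdots a_j$ is null, and this loop is represented by a nonseparating curve.

Repeating this in genus $2k-1$, we find $k$ disjoint tethered tori in which every $a_i$ is null. Then some $b_{i+1}\cdots b_j$ is a null curve crossing $a_j$ once. ∎

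When $n(G)$ is finite we put
$$N=n(G)+7 .$$
Every block of genus $N$ contains a null block of genus $7$. The genus bound in (H2) reads $g\ge6N+1$.

**Lemma 2.4.** *On a closed surface of genus greater than $N$, a curve $c$ belongs to a handle if and only if it is flat and nonseparating and $\bar\rho$ is onto on its complement.*

*Proof.* If $c'$ crosses $c$ once, then $\pi_1$ is generated by $c'$ and the loops missing $c$. This gives one direction.

Conversely, choose any $c'$ crossing $c$ once. Cut along $c$, and push one of the two boundary circles around a loop $\gamma$. Since $c$ is null, this multiplies $\bar\rho(c')$ by $\bar\rho(\gamma)^{\pm1}$. So we can make $c'$ null. The complement of $c\cup c'$ contains a null torus, and hence a flat curve. Apply Lemma 2.1(a). ∎

### Disc pushing

Let $(a,b)$ be a lever on $S$. Cut along $b$, and cap one of the two new circles so that $b$ is the counterclockwise boundary of the new disc. Call the result $S_b$. Since $\rho(\hat b)=z$, the structure extends to $S_b$.

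Fix a unit vector $v$ in the disc. Pushing the disc and regluing gives a homomorphism, up to the convention for the order of products,
$$P_b:\pi_1(US_b,v)\to\mathrm{Mod}(S).$$
It has the following properties. The first two are standard; see [FM, §4.2] and [S, §2.2].

* **(P1)** If $f$ is the identity near $b$, then $fP_b(\gamma)f^{-1}=P_b(f_*\gamma)$.
* **(P2)** If $\gamma$ is a simple loop through $v$, then $P_b(\hat\gamma)=T_{\gamma'}T_{\gamma''}^{-1}$. Here $\gamma',\gamma''$ are the parallel copies of $\gamma$ on the two sides of the disc.
* **(P3)** $P_b(\gamma)$ does not change the value of $\rho$ on loops missing $b$. In a loop crossing $b$ once, it inserts $\rho(\gamma)^{\pm1}$. In particular, it preserves $\rho$ if $\rho(\gamma)=1$.

Property (P3) holds because the push is isotopic to the identity on $S_b$ and appends $\gamma^{\pm1}$ to any path ending at $v$.

**Lemma 2.5.** *Suppose that two disjoint handles miss the lever $(a,b)$. Then $P_b(\gamma)\in\mathcal T(S)$ whenever $\rho(\gamma)=1$.*

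*Proof.* Let $K\le\pi_1(US_b,v)$ be normally generated by the loops $\hat c$, where $c$ belongs to a handle in $S_b$. By isotopy extension, every conjugate of such a $\hat c$ equals $\hat\gamma$ for a simple loop $\gamma$ through $v$ that is isotopic to $c$. Choose a flat curve that crosses $\gamma$ once and misses the disc. It forms a handle with each of $\gamma'$ and $\gamma''$. So $P_b(K)\subset\mathcal T(S)$ by (P2).

It remains to show that $\ker\rho\subset K$. The quotient map $\rho'$ by $K$ is itself a structure on $S_b$. Let $(a_1,b_1)$ and $(a_2,b_2)$ be the given handles, and let $b'$ be a band sum of $b_1$ and $b_2$. By (F1), with a suitable orientation, $(a_1,b')$ is a lever for both $\rho$ and $\rho'$.

Let $\gamma\in\ker\rho$. Since $\hat a_1\in K$, we may change $\gamma$ modulo $K$ so that it misses $b'$. The push $P_{b'}(\gamma)$ preserves $\rho$, so it takes $a_1$ to a curve in a handle. That curve has trivial $\rho'$-value. By (P3) for $\rho'$, this value is conjugate to $\rho'(\gamma)^{\pm1}$. Hence $\gamma\in K$. ∎

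## 3. Geometric preliminaries

Assume (H1). The complement of $\mathcal U$ consists of $\nu$ hyperplanes and one irreducible hypersurface, whose general point is a one-nodal curve. Therefore:

* the vanishing cycles form one $\Gamma$-orbit;
* their twists generate a normal subgroup $\Gamma_0\le\Gamma$;
* $\Gamma$ is generated by $\Gamma_0$ and the conjugates of the $h_x$.

In a coordinate ball in $X^\circ$, the Hamiltonian vector field of a local equation frames the curve. Under adjunction this field comes from a section of $Y$ over the whole ball. So Milnor fibres are null, and their Hamiltonian framings are compatible with $\rho$. The vanishing cycle of a node has winding number $0$, so it is flat.

We use the following theorem of Portilla Cuadrado and Salter.

* **(F5)** [PS, Theorems A and B] Consider an isolated plane curve singularity, not of type $A$ or $D$, whose Milnor fibre has genus at least $5$. Its geometric monodromy group is the stabilizer of the Hamiltonian framing. Its vanishing cycles are the nonseparating curves of winding number $0$.

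Fix $p\in X^\circ$. Take a section of $L$ with an $A_7$ singularity at $p$, and transport its framed Milnor fibre to $\Sigma$ along any path in $\mathcal U$. We call the result an *$A_7$-piece*.

**Lemma 3.1.** *Every $A_7$-piece lies in a null block $W$ of genus $12$, and its framing extends to a compatible framing $\phi$ of $W$, such that:*

* *$\Gamma_0$ contains the stabilizer of $\phi$ in $\mathrm{Mod}(W)$;*
* *every nonseparating curve in $W$ of winding number $0$ is a vanishing cycle.*

*Proof.* Choose coordinates in which the section is $s=y^2+x^8$. By (H1), $L$ generates $9$-jets at $p$, and the sections vanishing to order $10$ at $p$ have no other base point. By Bertini there is a section
$$s'\equiv y^4+x^9 \pmod{\mathfrak m_p^{10}}$$
whose zero curve lies in $X^\circ$ and is singular only at $p$.

This singularity is semi-quasihomogeneous. Its Milnor fibre $W$ is a block of genus $12$. Its Jacobian ideal contains $\mathfrak m_p^{10}$ by Nakayama's lemma, so $H^0(L)$ unfolds it versally. By (F5), $W$ has the two listed properties.

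For every $t\ge0$, the section $s+ts'$ has an $A_7$ singularity at $p$. For large $R$, the curve of $s+Rs'$ is close to that of $s'$. Choose a common small Milnor ball for $0\le t\le R$, and perturb this path into $\mathcal U$. Transport along it preserves the part of the curve in the small ball, together with its Hamiltonian framing. At the end of the path this part lies in $W$. Transporting $W$ back proves the lemma. ∎

The next lemma is a variant of the results on simple braid groups in [BS1].

**Lemma 3.2.** *Let $C$ be a closed surface. Let $\Lambda\subset C$ be an embedded connected graph without loop edges, with vertex set $Q$ of size $d\ge3$, whose complementary regions are discs. Let $p\in C\setminus\Lambda$. Then the group $\mathcal B$ generated by the half-twists along the edges is transitive on isotopy classes of simple arcs from $p$ to $Q$.*

*Proof.* Let $Z$ be a regular neighbourhood of $\Lambda$. We first show that $\mathcal B$ is normal in the braid group $\mathrm{Br}_d(Z)$.

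A spanning tree has a disc neighbourhood $D$, and its half-twists generate $\mathrm{Br}_d(D)$. Each remaining edge $e$ adds a band to $D$, giving an annulus $D_e$. The groups $\mathrm{Br}_d(D_e)$, together with $\mathrm{Br}_d(D)$, generate $\mathrm{Br}_d(Z)$. Let $\sigma_e$ be the half-twist along $e$, and put $K_e=\langle \mathrm{Br}_d(D),\sigma_e\rangle\subset\mathcal B$.

Complete $e$ by arcs in $D$ to an embedded $d$-gon with vertex set $Q$. The half-twists along its sides generate $K_e$. The rotation of the $d$-gon by one step permutes them, and it generates $\mathrm{Br}_d(D_e)$ together with $\mathrm{Br}_d(D)$. So $K_e$ is normal with cyclic quotient. It is therefore the kernel of $\mathrm{Br}_d(D_e)\to H_1(D_e)=\mathbb Z$.

Let $e'$ be another remaining edge. Since $d\ge3$, we can push a vertex not on $e'$ once around $D_e$ while missing $e'$. This braid commutes with $\sigma_{e'}$ and generates $\mathrm{Br}_d(D_e)/K_e$. So $\mathrm{Br}_d(D_e)$ conjugates $\sigma_{e'}$ into $\mathcal B$. This proves normality.

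The map $\mathrm{Br}_d(Z)\to\mathrm{Br}_d(C\setminus p)$ is onto. So the image of $\mathcal B$ is normal, and it contains all half-twists. Fix an arc $\alpha$ from $p$ to $Q$. The group $\mathrm{Br}_d(C\setminus p)$ is generated by half-twists and by pushes of another vertex along loops missing $\alpha$. Hence it equals $\mathcal B\cdot\mathrm{Stab}(\alpha)$. It is transitive on arcs, so $\mathcal B$ is too. ∎

## 4. Handles outside a fixed subsurface are vanishing

**Proposition 4.1.** *Assume only (H1). There is a subsurface $F\subset\Sigma$ of genus $2$ with two boundary circles such that every handle disjoint from $F$ consists of vanishing cycles. Moreover, $F$ lies in a genus $3$ block $F^+$ contained in an $A_7$-piece.*

### 4.1. A reducible curve

Write $L=L_1\otimes L_2$, where each $L_i$ is a product of at least $5+\nu$ very ample bundles. Fix coordinates $(x,y)$ at $p$. Let $V_i\subset H^0(L_i)$ consist of the sections whose germ at $p$ lies in the ideal $(y,x^3)$. This system embeds $X\setminus p$. Indeed, it contains all products of sections of three factors vanishing at $p$ with arbitrary sections of the remaining factors.

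Let $\mathcal P\subset V_1\times V_2$ be the set of pairs $(s_1,s_2)$ whose curves $C_1,C_2$ are smooth, lie in $X^\circ$, meet with multiplicity exactly $3$ at $p$, and meet transversally elsewhere. By Bertini, $\mathcal P$ is a nonempty Zariski open set, so it is connected. There are $d=L_1\cdot L_2-3\ge3$ transverse intersection points.

We may take $\Sigma$ to be a small smoothing of $C_1\cup C_2$. Then
$$\Sigma=F\cup C_1^*\cup C_2^* .$$
Here $F$ is the framed Milnor fibre of the $A_5$ point $p$. It has genus $2$ and two boundary circles. The surface $C_i^*$ is $C_i$ with discs about the intersection points removed. The surfaces $C_1^*$ and $C_2^*$ meet along the vanishing cycles $\Delta_1,\dots,\Delta_d$ of the nodes. Transport along paths in $\mathcal P$, perturbed into $\mathcal U$, preserves this decomposition and the framing of $F$.

Choose a nonzero $u_i\in H^0(L_i)$ that vanishes to order at least $4$ at $p$ and vanishes at all singular points of $X$. Let $Z_i$ be its reduced zero set. We use the affine pencils
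$$C_{i,t}=\{s_i+tu_i=0\},\qquad t\in\mathbb C .$$
Write $i'=3-i$. By Bertini and Sard, a general pair $(s_1,s_2)$ has the following properties for $i=1,2$.

* $C_i$ meets $Z_i\setminus p$ transversally, and it meets every component of $Z_i$ at a point other than $p$.
* The function $s_i/u_i$ on $X\setminus Z_i$ is Morse with distinct critical values. Away from $p$, the curve $C_{i'}$ is transverse to its singular fibres and misses their nodes.
* $C_1\cap C_2\cap Z_i=\{p\}$, and $s_i/u_i$ is Morse with distinct critical values on $C_{i'}\setminus Z_i$.

We fix such a pair. For every $t$, the curve $C_{i,t}$ lies in $X^\circ$, is smooth at the base points of the pencil, and meets $C_{i'}$ with multiplicity $3$ at $p$.

**Lemma 4.2.** *Let $\alpha\subset C_i^*$ be a simple arc from $\partial F$ to some $\Delta_j$. There is an $A_7$-piece $F'$ that contains $F\cup\alpha\cup\Delta_j$ and also contains an arc in $C_{i'}^*$ from $\partial F$ to $\Delta_j$. Its framing extends that of $F$ and gives $\Delta_j$ winding number $0$.*

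*Proof.* Some pair in $V_1\times V_2$ defines two smooth branches with contact $4$ at $p$. This is an $A_7$ singularity. For a nearby pair in $\mathcal P$ it splits into the $A_5$ point and one node. Its Milnor fibre is then the union of $F$ and two pairs of pants, one in each $C_i^*$, glued along the vanishing cycle of the node. Transport in $\mathcal P$ proves the lemma for one arc $\alpha_0\subset C_i^*$.

Now consider the map $\psi=-s_{i'}/u_{i'}:C_i\to\mathbb P^1$. Its zeros are the $d$ nodes, and $p$ is a pole. Join $0$ to the finite critical values by paths that meet only at $0$. Over each path lies an arc joining two distinct zeros through the critical point. These arcs form a graph $\Lambda$ onto which $\psi^{-1}(\mathbb C)$ deformation retracts. So Lemma 3.2 applies to $\Lambda$.

Each half-twist along an edge of $\Lambda$ is the motion of $\psi^{-1}(t)$ along a loop in $\mathbb C$. Take a general $w\in H^0(L)$, a small $\varepsilon$, and a general representative of the loop. Then
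$$s_i\,(s_{i'}+tu_{i'})+\varepsilon w$$
traces a loop in $\mathcal U$. Its monodromy preserves the decomposition and acts on $C_i^*$ by the given braid, up to boundary twists.

This monodromy can be taken to be the identity on $F$. Indeed, the Milnor fibres at $p$ form a bundle over a whole disc in $\mathbb C$ containing the loop.

By Lemma 3.2, these elements of $\Gamma$ carry $\alpha_0$ to any given $\alpha$, up to sliding its ends along the boundary circles. Such sliding does not change the pair of pants determined by the arc. ∎

Let $F^+$ be the union of $F$ with a band in one such $F'$ that joins the two boundary circles of $F$. It is a block of genus $3$.

**Lemma 4.3.** *The map $\rho:\pi_1(UC_1^*)\to\widehat G$ is onto. Its kernel is normally generated by the $\hat\Delta_j$ and by loops $\hat\delta$, where each $\delta$ is a vanishing cycle for $L$ that is nonseparating in $C_1^*$.*

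In particular, $\rho$ is a structure on $\Sigma$.

*Proof.* The pencil $C_{1,t}$ is a proper Lefschetz fibration over $\mathbb C$. The space $X\setminus Z_1$ is obtained from it by removing the constant sections given by the base points. So, up to homotopy, $X\setminus Z_1$ is $C_1\setminus Z_1$ with thimbles attached along curves $\delta_k$.

Choose the vanishing paths to avoid the finitely many $t$ for which $C_{1,t}$ is tangent to $C_2$ away from $p$. Then the thimbles can be chosen to miss $C_2$, and we may assume $\delta_k\subset C_1^*$.

Each $\delta_k$ is a vanishing cycle for $L$. To see this, add $\varepsilon w$ to the path $(s_1+tu_1)s_2$, where $w$ is general among the sections singular at the relevant node. This keeps that node and smooths the other singularities.

Each $\delta_k$ is nonseparating. Otherwise $L_1\sim D_1+D_2$ with $D_1\cdot D_2=1$. Then $D_j^2=L_1\cdot D_j-1\ge4$ for both $j$, contradicting the Hodge index theorem.

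Adjunction for $s_1s_2$ identifies $UC_1^*$ with $Y|_{C_1^*}$ up to homotopy. The loop $\hat\Delta_j$ extends to a section of $Y$ over the corresponding deleted disc. Hence
$$\pi_1(UC_1^*)/\langle\!\langle\hat\Delta_j\rangle\!\rangle=\pi_1(Y|_{C_1\setminus p}).$$
Likewise $\hat\delta_k$ extends to a section of $Y$ over its thimble. By van Kampen,
$$\pi_1(Y|_{X\setminus Z_1})=\pi_1(Y|_{C_1\setminus Z_1})/\langle\!\langle\hat\delta_k\rangle\!\rangle .$$

The group $\widehat G$ is obtained from this by killing one meridian for each component of $Z_1$. Each meridian can be taken to bound a section of $Y$ over a small disc in $C_1\setminus p$. So the meridians are already trivial in $\pi_1(Y|_{C_1\setminus p})$. Thus $\widehat G=\pi_1(Y|_{C_1\setminus p})/\langle\!\langle\hat\delta_k\rangle\!\rangle$. ∎

### 4.2. Proof of Proposition 4.1

By Lemma 2.1(c), $F$ contains a lever $(a,b)$ with Hamiltonian winding numbers $(0,1)$. By Lemma 3.1, $a$ is a vanishing cycle. Define the subgroup
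$$\Pi=\{\gamma\in\pi_1(U\Sigma_b,v):\ \rho(\gamma)=1,\ P_b(\gamma)\in\Gamma_0\}.$$
We do not know in advance that $\Pi$ is normal, so we must keep track of base paths. For paths $\eta,\eta'$ from $v$ with the same endpoint, write $\eta\sim\eta'$ if $\eta\eta'^{-1}\in\Pi$. This equivalence relation is preserved by appending a path on the right.

Let $F'$ be any piece from Lemma 4.2. By (P3) applied to the framing, and by Lemma 3.1,
$$\Pi\text{ contains every loop in }UF'_b\text{ that follows the framing.}\tag{1}$$

For $i=1,2$, choose a path $\tau_i$ in $UF_b$ that follows the framing from $v$ to a point $*_i$ over $F\cap C_i^*$. Choose it to lie over a simple arc missing $a$. Put
$$\Pi_i=\{\gamma\in\pi_1(UC_i^*,*_i):\tau_i\gamma\tau_i^{-1}\in\Pi\}.$$

**Step 1.** *Let $\eta$ be a path in $UC_i^*$ from $*_i$ to a point over $\Delta_j$. Then:*

(i) *the conjugate $\lambda_\eta$ of $\hat\Delta_j$ along $\eta$ lies in $\Pi_i$;*

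(ii) *$\tau_i\eta\sim\tau_{i'}\eta'$ for some path $\eta'$ in $UC_{i'}^*$.*

The fibre class is central, and we may append the same fibre path to $\eta$ and $\eta'$. So both statements depend only on the homotopy class of the projection $\alpha$ of $\eta$. We write $\lambda_\alpha$ for $\lambda_\eta$. If $\alpha$ is simple, both statements follow from Lemma 4.2 and (1).

In general we induct on the number of double points of $\alpha$. Write $\alpha=\alpha_1\alpha_2\alpha_3$, where $\alpha_2$ is a loop at a double point and the interior of $\alpha_3$ contains no double point of $\alpha$. Push the first strand through this double point along $\alpha_3$ and over the hole bounded by $\Delta_j$. The resulting arc $\alpha'$ has fewer double points, and so does $\alpha_1\alpha_3$.

The arc $\alpha'$ is, up to homotopy, the projection of $\lambda_{\alpha_1\alpha_3}^{\pm1}\eta$. By induction $\lambda_{\alpha_1\alpha_3}\in\Pi_i$, and (i) and (ii) hold for $\alpha'$. Hence they hold for $\alpha$.

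**Step 2.** *$\Pi_1$ is the kernel of $\rho$ on $\pi_1(UC_1^*)$.*

By Step 1(i) and Lemma 4.3, it suffices to show that $\Pi_1$ contains all conjugates of $\hat\delta$, for each $\delta$ in that lemma.

The twist $T_\delta$ lies in $\Gamma_0$ and is the identity on $F\cup C_2^*$. By (P1) it preserves $\Pi$. Applying it to Step 1(ii) gives $\tau_1T_\delta(\eta)\sim\tau_2\eta'\sim\tau_1\eta$. So
$$k(\eta):=T_\delta(\eta)\,\eta^{-1}\in\Pi_1$$
for every path $\eta$ in $UC_1^*$ as in Step 1.

Since $\delta$ is nonseparating, we can choose $\eta_0$ missing $\delta$ and $\eta_1$ crossing it once. Then $k(\eta_1)$ is a conjugate of $\hat\delta^{\pm1}$. For every $\gamma\in\pi_1(UC_1^*,*_1)$,
$$\gamma\,k(\eta_1)\,\gamma^{-1}=k(\gamma\eta_0)^{-1}\,k(\gamma\eta_1)\in\Pi_1 .$$

**Step 3.** *If $\gamma$ is a loop at $*_1$ in $U(C_1^*\cup C_2^*)$ with $\rho(\gamma)=1$, then $\tau_1\gamma\tau_1^{-1}\in\Pi$.*

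Write $\gamma$ as a concatenation of paths lying alternately over $C_1^*$ and $C_2^*$. Apply Step 1(ii) at each successive crossing of a circle $\Delta_j$. This gives $\tau_1\gamma\sim\tau_1\gamma'$ for a loop $\gamma'$ in $UC_1^*$. Since $\Pi\subset\ker\rho$, we have $\rho(\gamma')=1$. Step 2 now gives $\tau_1\gamma'\sim\tau_1$.

**Step 4.** Let $(c,c')$ be a handle in $C_1^*\cup C_2^*$. Extend the arc underlying $\tau_1$ to a simple arc that ends on $c$ and misses $c'$. Let $c^\#$ be the band sum of $c$ and $b$ along this arc. By Step 3 and (P2),
$$T_{c^\#}T_c^{-1}\in\Gamma_0 .$$

We finish with the braid relation, as in [S, §2.3]. The curve $a$ misses $c$ and crosses $c^\#$ once. Therefore
$$T_a\,(T_{c^\#}T_c^{-1})(a)=T_aT_{c^\#}(a)=c^\# .$$
So $c^\#$ is a vanishing cycle, and $T_c\in\Gamma_0$. By symmetry, $T_{c'}\in\Gamma_0$.

The curve $c'$ crosses each of $c^\#$ and $c$ once. By the braid relation, these three curves lie in one $\Gamma_0$-orbit. So $c$ and $c'$ are vanishing cycles. ∎

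## 5. Proof of Theorem A

Call a null block of genus $7$ *rich* if it contains two disjoint $\Gamma$-translates of $F^+$. By Proposition 4.1, every handle disjoint from a rich block consists of vanishing cycles. We show that every null block of genus $7$ is rich.

By Lemma 2.1(b) and (c), a framed block of genus $7$ contains two disjoint copies of any framed block of genus $3$. We use this twice.

*A rich block exists.* Let $W\supset F^+$ be given by Lemma 3.1. Choose a genus $7$ block in $W$, and two disjoint framed copies of $F^+$ inside it. By Lemmas 2.2 and 3.1, both copies are $\Gamma$-translates of $F^+$.

*Richness passes to disjoint blocks.* Let $W_1$ be rich, containing disjoint translates $F_1,F_2$ of $F^+$. Let $W_2$ be a null block of genus $7$ disjoint from $W_1$. Join $F_2$ to $W_2$ by a band missing $F_1$. This gives a null block $W_3$ of genus $10$ disjoint from $F_1$. Give it a compatible framing.

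Every nonseparating curve of winding number $0$ in $W_3$ lies in a handle in $W_3$, by Lemma 2.1(c). It is a vanishing cycle, because $W_3$ misses $F_1$. By Lemma 2.2, $\Gamma$ moves $F_2$ onto each of two disjoint framed copies of $F_2$ in $W_2$. So $W_2$ is rich.

*Connectivity.* Given two null blocks of genus $7$, choose a block of genus $N$ in the complement of each. Since $g\ge2N+1$, (F4) joins these by a sequence of genus $N$ blocks in which consecutive terms are disjoint. Each term contains a null block of genus $7$. Richness passes along this sequence, so every null block of genus $7$ is rich.

The complement of any handle contains a null block of genus $7$. Hence every curve in a handle is a vanishing cycle. Conversely, the vanishing cycles form one orbit of $\Gamma\le M$, so they all lie in handles. Lemma 2.4 now gives Theorem A. ∎

We have also proved
$$\Gamma_0=\mathcal T(\Sigma).\tag{2}$$

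## 6. Proof of Theorem B

Let $S$ be a block of genus $h$ with a structure for which $\partial S$ is null. Assume that $n(G)$ is finite. Fix an interval in $\partial S$. Let $\mathcal X(S)$ be the full subcomplex of the complex of tethered one-holed tori in (F4) spanned by the embeddings whose two standard curves are flat. We call its vertices *tethered handles*. The vertices of a simplex are ordered by the ends of their tethers.

**Lemma 6.1.** *If $h\ge2N+1$, then $\mathcal X(S)$ is connected and $\mathcal T(S)$ is transitive on its vertices. If $h\ge3N+2$, then $\mathcal X(S)$ is simply connected.*

*Proof.* Let $\mathcal Y$ be the complex of tethered genus $N$ blocks. Choosing a tethered handle inside each such block gives a simplicial map $\kappa:\mathcal Y\to\mathcal X(S)$. Every vertex of $\mathcal X(S)$ is adjacent to a vertex in the image of $\kappa$. Since $\mathcal Y$ is connected by (F4), so is $\mathcal X(S)$.

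Two adjacent vertices, with their tethers, lie in a null block of genus $9$ that meets $\partial S$ in an interval. To build it, add a null genus $7$ block from their complement. Choose a compatible framing that vanishes on the four standard curves. By Lemmas 2.2 and 2.1(c), an element of $\mathcal T(S)$ carries one vertex to the other. Transitivity follows.

Now let $h\ge3N+2$, and let $(v_i)$ be an edge loop. Choose $y_i\in\mathcal Y$ disjoint from $v_i$ and $v_{i+1}$, and tethered to the left of both. By (F4), $y_{i-1}$ and $y_i$ are joined by a path in the complement of $v_i$. The image of this path under $\kappa$ lies in the link of $v_i$. Also, $v_i,v_{i+1},\kappa(y_i)$ span a triangle. So our loop is homotopic to the image of a loop in $\mathcal Y$. By (F4), $\mathcal Y$ is simply connected. ∎

The stabilizer in $M(S)$ of a tethered handle is the group $M(S')$ of the complementary block $S'$. That block again carries a structure with null boundary. Iterating Lemma 6.1, we obtain
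$$S=S_0\,\natural\,W,\qquad M(S)=\mathcal T(S)\cdot M(S_0),\tag{3}$$
where $S_0$ has genus $2N$ and $W$ is null.

**Proposition 6.2.** *If $h\ge6N+1$, then $M(S)/\mathcal T(S)$ is abelian.*

*Proof.* We will find two disjoint subsurfaces, each of which carries the whole quotient.

Give $W$ a compatible framing $\phi$, and put $k=4N$. By Lemma 2.1(c), $W$ contains $k$ disjoint levers $(a_i,b_i)$ with winding numbers $(0,1)$. Let $R\subset W$ be a genus $k$ block containing them.

Cut along all the $b_i$ and cap as in Section 2. Let $\mathcal D$ be the group of pure braids of the $k$ capping discs, with their unit vectors, in the resulting surface. It maps to $\mathrm{Mod}(S)$ by pushing. Applying $\rho$ to the strands, with base paths in $W$, gives a surjection
$$\chi:\mathcal D\to\widehat G^{\,k}.$$

By the Fadell–Neuwirth sequences, every element of $\mathcal D$ is a product of $k$ pushes, one for each disc, with the other discs held fixed. If the element lies in $\ker\chi$, each of these pushes is along a loop in $\ker\rho$. So Lemma 2.5 shows that $\ker\chi$ maps into $\mathcal T(S)$.

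An element $f\in M(S_0)$ acts on $\mathcal D$ and preserves $\chi$. Hence
$$\Psi f\Psi^{-1}f^{-1}\in\mathcal T(S)\qquad\text{for all }\Psi\in\mathcal D .$$
By (3), the group $\Psi M(S_0)\Psi^{-1}$ lies in $M(S)$ and surjects onto $M(S)/\mathcal T(S)$.

Put $\rho'=\rho\circ\Psi_*$, and let $M'$ and $\mathcal T'$ be the groups of this structure. Conjugation by $\Psi$ gives $M'/\mathcal T'\cong M(S)/\mathcal T(S)$, and $M(S_0)$ surjects onto $M'/\mathcal T'$. Note that $\rho'=\rho$ on $S_0$.

We now choose $\Psi$. Using $\phi$, regard the restriction of a structure to $R$ as a homomorphism $\pi_1(R)\to\widehat G$. As in (P3), $\rho'$ kills each $b_i$ and sends $a_i$ to $\chi_i(\Psi)^{\pm1}$. So $\rho'|_R$ can be any homomorphism that factors through $\pi_1(V)$. Here $V$ is the genus $k$ handlebody with meridians $b_i$, whose boundary is $R$ with a disc added.

Since $k=4N$, we have $V\cong S_0\times[0,1]$. So $R$ contains a block $S_1$ of genus $2N$ for which $\pi_1(S_1)\to\pi_1(V)$ is an isomorphism. Tether $S_1$ in $W$ next to $S_0$. Choose $\Psi$ so that $(S_1,\rho')$ is isomorphic to $(S_0,\rho')$.

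The half-twist $\sigma$ exchanging these two tethered blocks preserves $\rho'$. Indeed, it exchanges their generators up to conjugation by boundary loops, and those loops have central image. So both $M(S_0)$ and $\sigma M(S_0)\sigma^{-1}$ surject onto $M'/\mathcal T'$. They have disjoint supports and therefore commute. Hence the quotient is abelian. ∎

We need one more known result, the case of dimension two of a theorem of Galatius and Randal-Williams.

* **(F6)** [GRW, Theorem 1.5] Consider the moduli space of $\theta$-surfaces with fixed boundary data that surject onto $\pi_1(B\mathbb G)$, and suppose it is nonempty. Stabilize it repeatedly by a framed one-holed torus whose standard curves have winding numbers $\pm1$. The Pontryagin–Thom map from the limit to $\Omega^\infty MT\theta$ is a homology isomorphism.

The fibre of $\theta$ is a $K(\widehat G,1)$. So the space of $\theta$-structures on $S$ relative to the boundary is homotopy discrete, and the component of $S$ in the moduli space is a $K(M(S),1)$. The Pontryagin–Thom map thus gives a homomorphism $M(S)\to\Omega$. It is natural in $\theta$ and compatible with gluing. If the structure extends over a capping disc, it sends a mapping class to the class of its closed mapping torus.

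**Proposition 6.3.** *If $h\ge3N+1$, then $H_1(M(S))\to\Omega$ is an isomorphism.*

*Proof.* Let $S_+$ be the boundary sum of $S$ with a handle. By Lemma 6.1, $\mathcal X(S_+)$ is simply connected. Applying that lemma to successive complements shows that $M(S_+)$ is transitive on $j$-simplices for $j\le2$.

Consider the spectral sequence of this action. For $j\le 2$, the term $E^1_{j,q}$ is the $q$-th homology of the stabilizer of a $j$-simplex. In total degree one the sequence converges to $H_1(M(S_+))$.

The bottom row begins $\mathbb Z\xleftarrow{0}\mathbb Z\xleftarrow{\cong}\mathbb Z$. So $E^2_{1,0}=E^2_{2,0}=0$.

The differential $E^1_{1,1}\to E^1_{0,1}=H_1(M(S))$ is the difference of two face maps. They differ by conjugation by the half-twist that exchanges the two handles of an edge. This half-twist commutes with the stabilizer of the edge, so the differential vanishes. Therefore $H_1(M(S))\to H_1(M(S_+))$ is an isomorphism.

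The same holds for all further stabilizations. By (F2), the sum of two handles is isomorphic to the sum of two of the tori in (F6), since both sums have Arf invariant $0$. So (F6) identifies the limit with $\pi_1MT\theta=\Omega$. ∎

*Proof of Theorem B.* Let $S$ be $\Sigma$ with an open disc removed. It has genus $g\ge6N+1$.

We first show that $\mathcal T(S)$ and $\pi_3^s$ have the same image in $\Omega$. Take $W$ as in (3), with a compatible framing. The stabilizer of this framing lies in $\mathcal T(S)$, by (F3) and Lemma 2.1(c). By Lemma 6.1 it contains a conjugate of each generator of $\mathcal T(S)$. So it has the same image in $\Omega$ as $\mathcal T(S)$.

The block $W$ has genus at least $29$, so Proposition 6.3 applies to its framing, for which $N=7$ and the bordism group is $\pi_3^s$. By naturality, the image in question is the image of $\pi_3^s$.

Propositions 6.2 and 6.3 now give
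$$M(S)/\mathcal T(S)\cong\Omega/\mathrm{im}\,\pi_3^s .$$

Pushing the removed disc along $\gamma\in\pi_1(U\Sigma)$ conjugates $\rho$ by $\rho(\gamma)^{\pm1}$. Since $\rho$ is onto, the map $M(S)\to M$ is onto. Its kernel consists of the pushes with $\rho(\gamma)$ central. Their mapping tori are the manifolds $\Sigma\times S^1$ with all possible extensions of $\rho$.

Finally, $\mathcal T(S)$ maps onto $\mathcal T(\Sigma)$. So $\beta$ induces an isomorphism $M/\mathcal T(\Sigma)\cong\mathcal A$. By (2), $\ker\beta=\Gamma_0$. The description of $\Gamma$ follows, since $\Gamma$ is generated by $\Gamma_0$ and the conjugates of the $h_x$. ∎

## 7. Proof of Corollary C

(1) Suppose that $G$ is finite. On the finite cover of $\Sigma$ defined by $\ker\bar\rho$, the homomorphism $\rho$ takes values in $\langle z\rangle$. This cover has nonzero Euler characteristic, so the fibre of its unit tangent bundle has finite order in homology. Hence $z$ has finite order, $\widehat G$ is finite, and $M$ has finite index.

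The space $B\mathbb G$ then has finite type and the rational homology of $BSO(2)$. So $\Omega$ is finitely generated, and $\Omega\otimes\mathbb Q=H_3(B\mathbb G;\mathbb Q)=0$. Thus $\mathcal A$ is finite, and $\Gamma$ has finite index by Theorem B.

If $G$ is infinite, it has an element $x$ of infinite order. Take a curve $c$ in a handle. As in Lemma 2.4, there is a curve $c'$ crossing $c$ once with $\bar\rho(c')=x$. For $k\ne0$ the curve $T_{c'}^k(c)$ is not null. So no nontrivial power of $T_{c'}$ lies in $M$, and the index is infinite. This direction uses the obstruction of [B].

For a toric surface, $G$ is the quotient of $\mathbb Z^2$ by the primitive ray generators of the fan, so it is finite cyclic. For an Enriques surface, $G=\mathbb Z/2$.

(2) If $G=1$, then $\widehat G=\mathbb Z/r$ for some $r\ge1$, and $\rho$ is an $r$-spin structure. By [CS1], in genus at least $5$ its stabilizer $M$ is generated by twists about nonseparating curves of winding number $0$. These curves are vanishing cycles by Theorem A. So $\Gamma=M$.

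(3) For an abelian surface, $Y$ is aspherical, so $B\mathbb G\simeq X$. Hence $\Omega\otimes\mathbb Q=H_3(X;\mathbb Q)=\mathbb Q^4$. Since $c_1(L)$ is nondegenerate, the centre of $\widehat G$ is $\langle z\rangle$. For every extension of $\rho$ over $\Sigma\times S^1$, the map to $X$ therefore factors through $\Sigma$ up to homotopy. Its class in $H_3(X)$ is zero. So $\mathcal A=M/\Gamma$ has rank $4$. ∎
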